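\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}} \newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\cU}{\mathcal{U}}
\newcommand{\fH}{\mathfrak{H}} \newcommand{\fA}{\mathfrak{A}}
\newcommand{\fL}{\mathfrak{L}} \newcommand{\fT}{\mathfrak{T}}
\newcommand{\lb}{\langle} \newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain} \newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma} \newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition} \newtheorem{dfn}[thm]{Definition}

\begin{document}

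\title[The energy-critical semi-relativistic Hartree equation]
{The energy-critical semi-relativistic Hartree equation with large non-radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing semi-relativistic Hartree equation with the energy-critical potential $|x|^{-2}$ is considered in dimensions $d\geq4$. This includes the Coulomb interaction in $\R^4$. Global well-posedness in the energy space is proved for all initial data, with no assumption on size or symmetry, and in the massless case all solutions are shown to scatter. In dimension $d=3$ the flow map is shown not to be smooth on the energy space.
\end{abstract}
\maketitle

\section{Introduction and Main Results}\label{sect:intro}
\noindent
This paper deals with the Cauchy problem
\begin{equation}\label{eq:main}
\begin{split}
i\partial_tu&=\sqrt{-\Delta+m^2}\,u+(|x|^{-2}\ast|u|^2)u\quad\text{in }\R\times\R^d,\\
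u(0,\cdot)&=\phi .
\end{split}
\end{equation}
The linear part is the kinetic energy of a relativistic particle of mass $m\geq0$, and the nonlinearity is a repulsive mean field. In $\R^4$ the kernel $|x|^{-2}$ is the Coulomb potential, so that \eqref{eq:main} is the semi-relativistic Schr\"odinger--Poisson system.

The flow preserves the $L^2$-norm and the energy
\[
E_m(u)=\int_{\R^d}\overline u\sqrt{-\Delta+m^2}\,u\,dx+\frac12\int_{\R^d}(|x|^{-2}\ast|u|^2)|u|^2\,dx .
\]
For $m=0$, both the equation and $E_0$ are invariant under $u\mapsto\lambda^{(d-1)/2}u(\lambda t,\lambda x)$. The problem is therefore \emph{energy-critical}. It is also critical in a second way. A wave packet of unit energy and unit frequency, whose directions fill a cap of small radius $\theta$, stays coherent for a time $\theta^{-2}$ and generates a potential of size $\theta^2$. Its self-interaction is thus of order one for every $\theta$, although its potential energy tends to zero with $\theta$.

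Our goal is to decide whether large solutions exist for all times. The main result answers this question for $d\geq4$.

\begin{thm}\label{thm:gwp}
Let $d\geq4$.
\begin{enumerate}
\item Let $m=0$. Then \eqref{eq:main} is globally well-posed in $\dot H^{1/2}(\R^d)$. Every solution satisfies
\[
\int_\R\big\||x|^{-2}\ast|u(t)|^2\big\|_{L^\infty}\,dt\leq C(E_0(\phi)),
\]
and there are $\phi_\pm\in\dot H^{1/2}(\R^d)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{-it\sqrt{-\Delta}}\phi_\pm\|_{\dot H^{1/2}}=0 .
\]
\item Let $m\geq0$ and $s\geq1/2$. Then \eqref{eq:main} is globally well-posed in $H^s(\R^d)$.
\end{enumerate}
\end{thm}

Here uniqueness holds among continuous curves in the data space with $|x|^{-2}\ast|u|^2\in L^1_{loc}(\R;L^\infty)$, and on compact time intervals the solution is a real analytic function of $\phi$. We do not claim scattering for $m>0$.

The Cauchy theory for potentials $|x|^{-\gamma}$ began with Lenzmann's work \cite{L07} on $\gamma=1$, $d=3$. Cho and Ozawa obtained large global solutions for $\gamma<2d/(d+1)$ in \cite{CO06}, and for $\gamma<(2d-1)/d$ with radial data in \cite{CO08}; see \cite{COSS09,CN10} for further developments. Rough or small data are treated in \cite{HL14,HT15,P14}. To our knowledge, global existence at the critical value $\gamma=2$ was not known for general large data in any dimension, even for smooth data. Related critical problems with stronger dispersion have been solved. We mention \cite{MXZ11} and \cite{MMRZ26} for the non-relativistic energy-critical and mass-critical Hartree equations, and \cite{GSWZ18} for radial fractional Schr\"odinger equations of order greater than one.

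The next result shows that the restriction on the dimension cannot be dropped from Theorem \ref{thm:gwp}.

\begin{thm}\label{thm:ill}
Let $d=3$, $m\geq0$ and $T>0$. There is no flow map for \eqref{eq:main} from a neighbourhood of zero in $H^{1/2}(\R^3)$ to $C([0,T];H^{1/2}(\R^3))$ which is $C^3$ at zero.
\end{thm}

Its proof is a variant of the example of Herr and Lenzmann \cite[Proposition 3.1]{HL14}. It leaves open whether smooth solutions are global in $\R^3$.

We prove Theorem \ref{thm:gwp} by induction on the energy, in the tradition of \cite{B99,CKSTT08,KM06}. Because of the packets described above, almost minimal counterexamples need not be compact modulo symmetries. For the wave equation such packets can be undone by a Lorentz transformation \cite{R12}, but \eqref{eq:main} is not Lorentz invariant. We show that they are governed by a mass-critical system of Schr\"odinger equations in the $d-1$ transverse variables, in which each longitudinal frequency acts as a particle mass. We rule them out by following Dodson's strategy \cite{D12} of long-time Strichartz and interaction Morawetz estimates. The main new difficulty is that neither the number of masses nor their ratios are bounded. The potential of a light component is then not a small perturbation of the endpoint Strichartz estimate for a heavy one. Lemma \ref{lem:step} overcomes this by a smoothing estimate which is uniform in the masses.

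Section \ref{sect:lwp} contains the linear estimates and the local theory. Theorem \ref{thm:gwp} is proved in Section \ref{sect:gwp}, and Theorem \ref{thm:ill} in Section \ref{sect:ill}.

\section{Local well-posedness}\label{sect:lwp}
\noindent
We start with the notation. Until the end of Section \ref{sect:gwp} we assume $d\geq4$, and $m=0$ unless stated otherwise. We write $\cH=\dot H^{1/2}(\R^d)$ with norm $\|\cdot\|$, as well as $E=E_0$, $D=-i\nabla$ and $U(t)=e^{-it|D|}$. Set
\[
V[f,g]=|x|^{-2}\ast(f\overline g),\qquad V[f]=V[f,f],\qquad\|f\|_Z=\|V[f]\|_{L^\infty}^{1/2}.
\]
For functions on a time interval $I$ we put
\[
S(u,I)=\int_I\|u\|_Z^2\,dt,\qquad\cB(u,w)=\int_I\int V[u]|w|^2\,dx\,dt,
\]
and $\|u\|_X=\|u\|_{L^\infty\cH}+\|u\|_{L^2Z}$. Note that
\begin{equation}\label{eq:Bsym}
\cB(u,w)=\cB(w,u)\leq\|u\|_{L^2Z}^2\|w\|_{L^\infty L^2}^2 .
\end{equation}

In any dimension, $\chi$ denotes a smooth radial function with $0\leq\chi\leq1$, equal to one on the unit ball and supported in the ball of radius $2$. For a unit vector $e$, $0<\theta\leq2$ and $R\geq1$ let
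\[
\Sigma_R=\Sigma_R(e,\theta)=\big\{\xi:\ R^{-1}\leq|\xi|\leq R,\ \big|\xi/|\xi|-e\big|\leq R\theta\big\}.
\]
Let $\Pi_R$ be the Fourier multiplier with symbol
\[
\chi(\xi/R)\,(1-\chi(2R\xi))\,\chi\big((\xi/|\xi|-e)/(R\theta)\big),
\]
which is one on $\Sigma_R$ and supported in $\Sigma_{2R}$. Rescaling the frequencies orthogonal to $e$ by $\theta$ shows the following, for $|s|\leq1$ and $\theta^2|t|\leq T$:
\begin{equation}\label{eq:kernel}
|D|^s\Pi_RU(t)f=k_t(\cdot-te)\ast f,\qquad\int(1+\theta|x|)|k_t(x)|\,dx\ls_{R,T}1 .
\end{equation}

We split $x=(z,y)\in\R\times\R^{d-1}$ and $\xi=(\zeta,\eta)$. Let $p=2(d-1)/(d-3)$ and $Y=L^2_zL^{p,2}_y$. By H\"older's inequality in Lorentz spaces,
\begin{equation}\label{eq:holder}
\|f\|_Z\leq\sup_{y_0}\big\||y-y_0|^{-1}f\big\|_{L^2}\ls\|f\|_Y .
\end{equation}

We use the endpoint theorem of Keel and Tao \cite[Theorem 10.1]{KT98} in the following form. Let $T(t)$ be uniformly bounded on $L^2(\R^{d-1})$, with $\|T(t)T(s)^*\|_{L^1\to L^\infty}\ls(\zeta/|t-s|)^{(d-1)/2}$. Then $\|Tf\|_{L^2L^{p,2}}\ls\zeta^{1/2}\|f\|_{L^2}$, and the retarded operator maps $L^2L^{p',2}$ to $L^2L^{p,2}$ with norm $O(\zeta)$. In particular, if $(i\partial_t+\frac1{2\zeta}\Delta_y)\varphi=F_1+F_2$, then
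\begin{equation}\label{eq:KT}
\begin{split}
\|\varphi\|_{L^2Y}+\zeta^{\frac12}\|\varphi\|_{L^\infty L^2}
\ls{}&\zeta^{\frac12}\big(\|\varphi(t_0)\|_{L^2}+\|F_1\|_{L^1L^2}\big)\\&+\zeta\|F_2\|_{L^2Y^*}.
\end{split}
\end{equation}

\begin{lem}\label{lem:str}
Let $u=U(t)f$.
\begin{enumerate}
\item We have $\|u\|_{L^2Z}\ls\|f\|$.
\item If $\widehat f$ is supported in $\Sigma_R(e,\theta)$, then $\|u(t)\|_Z\ls_R\theta\|f\|$, and for all $r,\nu>0$
\begin{align}
\int\sup_x\int_{|x-x'|\leq r}\frac{|u(t,x')|^2}{|x-x'|^2}\,dx'dt&\ls R^2\theta r\|f\|^2,\label{eq:near}\\
\|(1-\chi(D/\nu))V[u]\|_{L^1L^\infty}&\ls(R^2\theta/\nu)^{1/2}\|f\|^2.\label{eq:band}
\end{align}
Moreover, if $m_C(t)=\int_C|u(t)|^2dx$, where $C$ runs through a tiling of $\R^d$ by cubes of side $1/\theta$, then
\begin{equation}\label{eq:cubes}
\theta^2\int\|m_C(t)\|_{\ell^{p/2}}\,dt\ls\|f\|^2 .
\end{equation}
\item If $f=\Pi_Rh$, with $h$ supported in a ball of radius $R/\theta$, then $S(u,\{\theta^2|t|>T\})\ls_RT^{-1}\|h\|_{L^2}^2$.
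\end{enumerate}
\end{lem}

\begin{proof}
After a finite smooth partition of the directions and a rotation, we may assume $|\eta|\leq\zeta$ on the support of $\widehat f$. In Parts (2) and (3) we may also assume $|\eta|\ls R^2\theta$: if $R\theta$ is small, take $e$ as the $z$-axis, and otherwise this is automatic. Let $\tilde u(t,\zeta,y)$ be the Fourier transform of $u$ in $z$. By Plancherel's theorem and H\"older's inequality as in \eqref{eq:holder},
\begin{equation}\label{eq:slices}
\|u(t)\|_Z^2\ls\int\|\tilde u(t,\zeta)\|_{L^{p,2}}^2\,d\zeta .
\end{equation}
By stationary phase, the Keel--Tao theorem applies to $T(t)=e^{-it\sqrt{\zeta^2-\Delta_y}}\chi(D_y/\zeta)$. Hence the time integral of the right hand side of \eqref{eq:slices} is $O(\|f\|^2)$. This proves Part (1).

The first claim of Part (2) is Hardy's inequality in $y$. Bernstein's inequality gives
\[
\int_{|y-y_0|\leq r}\frac{|\tilde u|^2}{|y-y_0|^2}\,dy\ls\min\{1,(R^2\theta r)^{d-3}\}\|\tilde u\|_{L^{p,2}}^2,
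\]
and \eqref{eq:near} follows. The function $(1-\chi(D/\nu))|x|^{-2}$ is $O(|x|^{-2}(1+\nu|x|)^{-1})$. So the left hand side of \eqref{eq:band} is $O(R^2\theta r+(\nu r)^{-1})\|f\|^2$, and we optimize in $r$. For \eqref{eq:cubes} we may take cubes parallel to the axes. Adding the masses in each column in the $z$-direction and using H\"older's inequality, we get
\[
\theta^2\|m_C\|_{\ell^{p/2}}\ls\Big\|\int|u|^2dz\Big\|_{L^{p/2}_y}\ls\int\|\tilde u\|_{L^p}^2\,d\zeta .
\]

For Part (3), interpolation shows that $T(t)$ maps $L^{p',2}$ to $L^{p,2}$ with norm $O(\zeta/|t|)$. Since $\|\tilde h(\zeta)\|_{L^{p',2}}\ls R\theta^{-1}\|\tilde h(\zeta)\|_{L^2}$, estimate \eqref{eq:slices} yields $\|u(t)\|_Z\ls_R(\theta|t|)^{-1}\|h\|_{L^2}$.
\end{proof}

The next lemma is a form of the usual transversal bilinear estimate, cp.\ \cite{B98}.

\begin{lem}\label{lem:far}
Let $\vartheta\geq2d\theta$. Suppose that $|\xi/|\xi|-e|$ is at most $\theta$ on the support of $\widehat f$ and at least $\vartheta$ on the support of $\widehat g$. Then
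\[
\int\iint_{|x-x'|\geq r}\frac{|Uf(x)|^2|Ug(x')|^2}{|x-x'|^2}\,dx\,dx'dt\ls\frac{\|f\|_{L^2}^2\|g\|_{L^2}^2}{r\vartheta}.
\]
\end{lem}

\begin{proof}
After splitting $g$ into $2d$ pieces, we may assume that $\xi_1'/|\xi'|-\xi_1/|\xi|\gs\vartheta$ on the product of the supports. The kernel is $O((r^2+(x_1-x_1')^2)^{-1})$. It therefore suffices to bound the integral of $|Uf(x)Ug(x')|^2$ over $t$ and over a hyperplane $x_1-x_1'=\mathrm{const}$ by $C\vartheta^{-1}\|f\|_{L^2}^2\|g\|_{L^2}^2$. This follows from Plancherel's theorem, because $(\xi_1,\xi_1')\mapsto(\xi_1+\xi_1',|\xi|+|\xi'|)$ is at most two-to-one, with Jacobian of size $\gs\vartheta$.
\end{proof}

\begin{lem}\label{lem:mult}
For $0\leq s\leq1$ we have $\|V[f,g]h\|_{\dot H^s}\ls\|f\|_Z\|g\|_Z\|h\|_{\dot H^s}$.
\end{lem}

\begin{proof}
By polarization and interpolation we may assume $f=g$, $\|f\|_Z=1$ and $s=1$. Since $d\geq4$, the function $G=1+V[f]$ is superharmonic, and $1\leq G\leq2$. After mollifying $G$,
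\[
0\leq\int(-\Delta G)\frac{|h|^2}{G}\leq2\int\frac{|\nabla G|}{G}|h||\nabla h|-\int\frac{|\nabla G|^2}{G^2}|h|^2 .
\]
Thus $\|h\nabla G\|_{L^2}\leq4\|\nabla h\|_{L^2}$.
\end{proof}

Since $|V[f,g]|^2\leq V[f]V[g]$, interpolation between $L^2$ and $\dot H^1$ also gives
\begin{equation}\label{eq:gain}
\|V[f,g]h\|_{L^1\cH}\ls\|f\|_{L^2Z}\,\cB(g,h)^{\frac14}\big(\|g\|_{L^2Z}\|h\|_{L^\infty\dot H^1}\big)^{\frac12},
\end{equation}
and the same bound holds for $V[g,f]h$.

\begin{pro}\label{pro:lwp}
Every $\phi\in\cH$ gives rise to a unique maximal solution $u\in C(I;\cH)\cap L^2_{loc}(I;Z)$, which conserves $E$. If $S(u,[0,\sup I))<\infty$, then $\sup I=\infty$ and $u$ scatters forward in time; likewise backward. Small data satisfy $S(u,\R)\ls\|\phi\|^2$.

Further, let $(i\partial_t-|D|)u_j=V[u_j]u_j+g_j$ for $j=1,2$ on an interval containing $t_0$, and let $\|u_1\|_X\leq A$. Then
\begin{equation}\label{eq:stab}
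\|u_1-u_2\|_X\ls_A\|u_1(t_0)-u_2(t_0)\|+\|g_1-g_2\|_{L^1\cH},
\end{equation}
provided that the right hand side is small in terms of $A$.
\end{pro}

\begin{proof}
Lemmas \ref{lem:str} and \ref{lem:mult} give
\begin{align*}
\|u\|_X&\ls\|u(t_0)\|+\|(i\partial_t-|D|)u\|_{L^1\cH},\\
\|V[f,g]h\|_{L^1\cH}&\ls\|f\|_{L^2Z}\|g\|_{L^2Z}\|h\|_{L^\infty\cH}.
\end{align*}
Hence the Duhamel map is an analytic contraction on intervals where $\|U\phi\|_{L^2Z}$ is small in terms of $\|\phi\|$. The same estimates give the scattering criterion. Applied on finitely many subintervals where $\|u_1\|_{L^2Z}$ is small, they give \eqref{eq:stab}. By Lemma \ref{lem:mult} and Gronwall's inequality, $H^1$-regularity persists. For $H^1$-solutions the energy can be differentiated and is constant, and \eqref{eq:stab} extends this to all solutions.
\end{proof}

\section{Global well-posedness and scattering}\label{sect:gwp}
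\noindent
Let $\mathcal S(E)$ be the supremum of $S(u,I)$ over all solutions of energy at most $E$, and let $E_c=\sup\{E:\mathcal S(E)<\infty\}$. We know that $E_c>0$. Up to Subsection \ref{sub:end} we assume that $E_c<\infty$, and we allow all constants to depend on $E_c$.

To avoid repeated extraction of subsequences, all limits in $n$ are taken along a fixed free ultrafilter. The phrase ``for large $n$'' refers to a set in this ultrafilter. We often omit the index $n$.

\subsection{Localization of critical sequences}

\begin{dfn}
A sequence $(\phi_n)$ in $\cH$ is \emph{critical} if $\lim E(\phi_n)\leq E_c$ and if, for the corresponding solutions $u_n$, the quantity $S$ tends to infinity on both the positive and the negative part of the lifespan. A \emph{window} is a sequence of compact intervals $I_n\ni0$ such that $S(u_n,I_n)$ is bounded.
\end{dfn}

Critical sequences exist by the definition of $E_c$, and they satisfy $\lim\|\phi_n\|>0$. If $s_n$ lies in a window, then $(u_n(s_n))$ is critical as well. Let $\cU_n(t)$ be the propagator of the linear equation $i\partial_tw=(|D|+V[u_n])w$. By Lemma \ref{lem:mult}, on a window it is bounded on $\dot H^s$ for $0\leq s\leq1$, and from $\cH$ to $X$.

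\begin{lem}\label{lem:split}
Let $\phi=\phi^1+\phi^2$ be critical, with bounded summands, and put $u^j=\cU\phi^j$. Suppose that on every window
\begin{gather}
\|(V[u]-V[u^1])u^1\|_{L^1\cH}\to0,\label{eq:splita}\\
\sup_t\Big(|\lb u^1,u^2\rb_\cH|+\int V[u^1]|u^2|^2dx\Big)\to0.\label{eq:splitb}
\end{gather}
Then $\phi^1\to0$ or $\phi^2\to0$.
\end{lem}

\begin{proof}
Suppose that $\lim\|\phi^j\|^2\geq2\sigma>0$ for $j=1,2$, and let $L=\mathcal S(E_c-\sigma)$. Fix a window. By \eqref{eq:splitb} and Cauchy--Schwarz, $E(u)=E(u^1)+E(u^2)+o(1)$ uniformly in time. In particular $E(\phi^1)\leq E_c-\sigma$ for large $n$. By \eqref{eq:splita} and \eqref{eq:stab}, $u^1$ differs by $o(1)$ in $X$ from the solution with data $\phi^1$. It follows that $S(u^1,I_n)\leq L+1$ and $E(u^2(t))\leq E_c-\sigma$ on $I_n$.

Divide $I_n$ into at most $1+(L+1)/\eps$ intervals $J$ with $S(u^1,J)\leq\eps$. The function $u^2$ solves \eqref{eq:main} with the error $(V[u^1]+2\re V[u^1,u^2])u^2$. On an initial segment of $J$ where $S(u^2)\leq L+1$, this error is $O_L(\eps^{1/2})$ in $L^1\cH$. If $\eps=\eps(L)$ is small, \eqref{eq:stab} and continuity give $S(u^2,J)\leq L+1$. So $\lim S(u,I_n)$ has a bound independent of the window. This is impossible for a critical sequence.
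\end{proof}

For $\phi\in\cH\setminus\{0\}$ consider the measure $|\xi||\widehat\phi|^2d\xi$. Let $\lambda(\phi)$ be a median of $|\xi|$. Let $\theta(\phi)\in(0,2]$ be the least radius for which some cone $\{|\xi/|\xi|-e|\leq\theta\}$ carries half of the measure, and let $e(\phi)$ be the axis of such a cone. Let $x(\phi)$ be a coordinatewise median of $||D|^{1/2}\phi|^2dx$.

Let $\fH$ be the Hilbert space of those bounded sequences in $\cH$, modulo null sequences, for which
\[
\lim_{R\to\infty}\lim_n\|1_{|D|\notin[1/R,R]}f_n\|=0 .
\]
Its inner product is $\lim\lb f_n,g_n\rb_\cH$. We call a sequence \emph{band-limited} if its Fourier supports lie in a fixed compact annulus.

\begin{lem}\label{lem:freq}
A critical sequence with $\lambda(\phi_n)=1$ belongs to $\fH$.
\end{lem}

\begin{proof}
Otherwise a fixed amount of the norm lies in $|\xi|\geq R_n$ or in $|\xi|\leq1/R_n$, where $R_n\to\infty$. By pigeonholing, there is an annulus between this region and the unit sphere which carries $o(1)$ of the norm, and whose radii have ratio tending to infinity. Rescale the geometric mean of these radii to $1$ and split $\phi=\phi^1+\phi^2$ at $|\xi|=1$. Neither part tends to zero, while $\|\phi^1\|_{\dot H^1}+\|\phi^2\|_{L^2}\to0$. Hence $\|u^1\|_{L^\infty\dot H^1}+\|u^2\|_{L^\infty L^2}\to0$ on every window. Now \eqref{eq:Bsym} and \eqref{eq:gain} imply \eqref{eq:splita}, and Hardy's inequality implies \eqref{eq:splitb}. This contradicts Lemma \ref{lem:split}.
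\end{proof}

Given sequences $e_n,\theta_n,t_n,x_n$, we define two closed subspaces of $\fH$. The space $\fA=\fA(e,\theta)$ is generated by the sequences with Fourier support in $\Sigma_R(e_n,\theta_n)$ for some $R$. Its subspace $\fL=\fL(e,\theta,t,x)$ is generated by the sequences $U(-t_n)\Pi_Rh_n$, where $h_n$ is bounded in $L^2$ and supported in $B(x_n,R/\theta_n)$. From \eqref{eq:kernel} we obtain, for $f\in\fA$,
\begin{align*}
f\in\fL&\iff\lim_{\Lambda\to\infty}\lim_n\|\Pi_RU(t_n)f_n\|_{L^2(\theta_n|x-x_n|\geq\Lambda)}=0\ \text{ for all }R,\\
f\perp\fL&\iff\lim_n\|\Pi_RU(t_n)f_n\|_{L^2(\theta_n|x-x_n|\leq\Lambda)}=0\ \text{ for all }R,\Lambda .
\end{align*}
These spaces and their orthogonal complements are invariant under multipliers $\beta(|D|)$ with $\beta\in C_0^\infty(0,\infty)$. In particular, band-limited sequences are dense in each of them.

By a \emph{piecewise free wave with data in} a subspace $\fT\subset\fH$ we mean a function $\sum_i1_{J_{n,i}}(t)U(t)g_{n,i}$, with a fixed finite number of intervals $J_{n,i}$ and with $(g_{n,i})_n\in\fT$.

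\begin{lem}\label{lem:dich}
Let $\phi\in\fH$ be critical, and let $\fT$ be $\fA$ or $\fL$.
\begin{enumerate}
\item If $f\in\fT$, then on every window $\cU f$ can be approximated arbitrarily well in $X$ by piecewise free waves with data in $\fT$. The same holds for $\fT^\perp$. For $f\in\fA$ we also have
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\lim_n\|(1-\Pi_R)(V[u]Uf)\|_{L^1\cH}=0 .
\end{equation}
\item Either $\phi\in\fT$ or $\phi\perp\fT$.
\end{enumerate}
\end{lem}

\begin{proof}
{\it Step 1.} We claim that $\cB(Uf,Ug)\to0$ on $\R$ for band-limited $f\in\fT$ and $g\in\fT^\perp$. By \eqref{eq:Bsym} we may assume that $f$ is a generator.

If $\fT=\fA$, then for any $\Lambda$ we may assume that $|\xi/|\xi|-e|\geq\Lambda\theta$ on the support of $\widehat g$. Estimate \eqref{eq:near} and Lemma \ref{lem:far}, with $r=\Lambda^{-1/2}\theta^{-1}$, give the bound $O(\Lambda^{-1/2})$.

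If $\fT=\fL$, the previous case allows us to assume $g\in\fA$. The times $\theta^2|t-t_n|>T$ contribute $O(1/T)$, by \eqref{eq:Bsym} and Lemma \ref{lem:str}(3). At the remaining times we use \eqref{eq:kernel}. The mass of $Uf$ outside the ball of radius $\Lambda/\theta$ around $x_n+(t-t_n)e$ is small if $\Lambda$ is large. The mass of $Ug$ in the doubled ball is $o(1)$. Both contributions are controlled by \eqref{eq:Bsym}. The remaining pairs of points have distance at least $\Lambda/\theta$ and contribute $O(T/\Lambda^2)$. This proves the claim.

As a consequence, for all $f\in\fT$, $g\in\fT^\perp$ and all $w$ bounded in $L^2Z$,
\begin{equation}\label{eq:dec}
\|V[w,Ug]Uf\|_{L^1\cH}\to0,\qquad\sup_t\int V[Uf]|Ug|^2dx\to0,
\end{equation}
and likewise for $V[Ug,w]$. Indeed, by density it is enough to consider band-limited $f,g$. Then the first statement follows from \eqref{eq:gain}. The second concerns a uniformly Lipschitz, nonnegative function of $t$ whose integral tends to zero.

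{\it Step 2.} Fix a window and let $T_J=\int_JU(-t)V[u(t)]U(t)\,dt$. Divide the positive part of the window into $k$ consecutive intervals $J_i$ with $S(u,J_i)\ls1/k$, and set $g_1=f$, $g_{i+1}=g_i-iT_{J_i}g_i$. Each step has an error $O(k^{-2})$ by Lemma \ref{lem:mult}. Thus $\|\cU f-Ug_i\|_{X(J_i)}\ls1/k$, and the total error in $X$ is $O(k^{-1/2})$. The negative part is treated in the same way.

So Part (1) reduces to \eqref{eq:tight} and the invariance of $\fT$ and $\fT^\perp$ under $T_J$. Since $T_J$ is bounded on $L^2$ and $\dot H^1$, it preserves $\fH$. In particular, $u$ is approximated by piecewise free waves with data in $\fH$.

{\it Step 3.} We prove \eqref{eq:tight}, which implies $T_J\fA\subset\fA$. Let $f$ be a generator. If $\lim\theta_n>0$, the bounds in $L^2$ and $\dot H^1$ suffice. Let $\theta_n\to0$. By Step 2 we may replace $u$ by $Ug$ with $g\in\fH$. By \eqref{eq:dec} we may take $g\in\fA$, and then a generator of $\fA$. By \eqref{eq:band} and interpolation, we may replace $V[Ug]$ by $\chi(D/(\Lambda\theta))V[Ug]$ with $\Lambda$ large. The product with $Uf$ then has Fourier support in some $\Sigma_R$.

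Now let $f$ be a generator of $\fL$, and replace $u$ by a band-limited piecewise free wave. The times $\theta^2|t-t_n|>T$ contribute $O(T^{-1/4})$ to $T_Jf$, by \eqref{eq:gain}, \eqref{eq:Bsym} and Lemma \ref{lem:str}(3). The contribution of the other times lies in $\fL$ by \eqref{eq:kernel}. Hence $T_J\fL\subset\fL$.

Finally, $T_J$ is symmetric on $L^2$. For band-limited $f\in\fT$ and $g\in\fT^\perp$, and a suitable $\beta\in C_0^\infty(0,\infty)$, we therefore have
\[
\lb T_Jg,f\rb_\cH=\lb g,\beta(|D|)T_J|D|f\rb_\cH\to0 .
\]
So $\fT^\perp$ is invariant too.

{\it Step 4.} Write $\phi=\phi^1+\phi^2\in\fT\oplus\fT^\perp$. Part (1) and \eqref{eq:dec} imply \eqref{eq:splita} and \eqref{eq:splitb}. Part (2) now follows from Lemma \ref{lem:split}.
\end{proof}

\begin{pro}\label{pro:loc}
Let $\phi$ be critical with $\lambda(\phi_n)=1$, and let $e_n,\theta_n,x_n$ be its parameters. On every window, $\lim\theta_n^2|I_n|<\infty$, and this limit is positive if $S(u_n,I_n)=1$. For all $s_n\in I_n$ we have
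\[
(u_n(s_n))\in\fL(e,\theta,0,x+se).
\]
\end{pro}

\begin{proof}
By Lemmas \ref{lem:freq} and \ref{lem:dich} and the definition of $\theta_n$, we have $\phi\in\fA(e,\theta)$, and
\begin{equation}\label{eq:nocap}
\phi\perp\fA(e',\theta')\quad\text{whenever }\theta_n'/\theta_n\to0 .
\end{equation}
Suppose that $\phi\perp\fL(e,\theta,t,x')$ for all sequences $t_n,x_n'$. Fix $R$ and let $w=U\Pi_R\phi$. The masses $m_C(t)$ of $w$ then tend to zero uniformly in $C$ and $t$. We show that $\cB(w,w)\to0$ by splitting the kernel into three ranges.

The range $\theta|x-x'|\leq\eps$ contributes $O(\eps)$, by \eqref{eq:near}.

The range $\eps\leq\theta|x-x'|\leq\Lambda$ contributes at most a multiple of
\[
\theta^2\int\sum_Cm_C^2\,dt\leq\theta^2\int\|m_C\|_{\ell^{p/2}}\|m_C\|_{\ell^{(d-1)/2}}\,dt .
\]
This tends to zero by \eqref{eq:cubes}, since $(d-1)/2>1$.

In the range $\theta|x-x'|\geq\Lambda$ we use an almost orthogonal decomposition, as in \cite{KT99,HL14}. Write $w=\sum w_\kappa$, according to a partition of the directions into cells of diameter $\sim\eps\theta$. The number of terms is bounded in $n$. Expand the integrand into products $w_{\kappa_1}\overline{w_{\kappa_2}}(x)\,w_{\kappa_3}\overline{w_{\kappa_4}}(x')$. By Cauchy--Schwarz and Lemma \ref{lem:far}, such a term is $O_\eps(\Lambda^{-1/2})$, unless each of $\kappa_1,\kappa_2$ is within $O(\eps\theta)$ of each of $\kappa_3,\kappa_4$. By \eqref{eq:Bsym}, the remaining terms add up to $O(\max_\kappa\|w_\kappa(0)\|^2)$. By \eqref{eq:nocap} and a diagonal argument, the limit of this maximum in $n$ tends to zero with $\eps$.

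Thus $\cB(w,w)\to0$ for every $R$. By \eqref{eq:gain}, $V[U\phi]U\phi\to0$ in $L^1(\R;\cH)$. Then \eqref{eq:stab} bounds $S(u_n,\R)$, which is a contradiction. Lemma \ref{lem:dich}(2) now gives $\phi\in\fL(e,\theta,t,x')$ for some $t_n,x_n'$.

By Lemmas \ref{lem:dich}(1) and \ref{lem:str}(3), on every window
\[
\lim_{T\to\infty}\lim_nS(u_n,I_n\cap\{\theta_n^2|t-t_n|>T\})=0 .
\]
Apply this to the window obtained by attaching an interval with $S=1$ to each end of $I_n$. Both attached intervals must meet $\{\theta_n^2|t-t_n|\leq T\}$ for some $T$, so this set contains $I_n$. Together with Lemma \ref{lem:dich}(1) and \eqref{eq:kernel}, this gives the localization of $u_n(s_n)$. The centre at time zero can be taken to be $x_n$, because a median lies within $O(1/\theta_n)$ of it. The lower bound on $|I_n|$ follows from Lemma \ref{lem:dich}(1) and the first claim of Lemma \ref{lem:str}(2).
\end{proof}

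For a solution $u$ we write $\lambda(t)=\lambda(u(t))$, and similarly for the other parameters. Arguing by contradiction, we obtain a uniform version of Proposition \ref{pro:loc}.

\begin{cor}\label{cor:unif}
For every $\eps>0$ there is $R$ with the following property. Let $u$ be a solution with $E(u)\leq E_c+1/R$ and with $S\geq R$ on both sides of $t$. Then, with the parameters taken at time $t$,
\[
\int_{\xi\notin\lambda\Sigma_R(e,\theta)}|\xi||\widehat u(t)|^2d\xi+\int_{\lambda\theta|x-x(t)|\geq R}\big||D|^{\frac12}u(t)\big|^2dx\leq\eps .
\]
Moreover, if $t,t'\in I$ and $S(u,I)=1$, then, with constants independent of $\eps$,
\begin{gather*}
|I|\sim\lambda(t)^{-1}\theta(t)^{-2},\qquad\lambda(t')\sim\lambda(t),\qquad\theta(t')\sim\theta(t),\\
|e(t')-e(t)|\ls\theta(t),\qquad|x(t')-x(t)|\ls|I| .
\end{gather*}
\end{cor}

\subsection{Concentration in angle}

\begin{pro}\label{pro:iso}
There is a critical sequence with $\theta(\phi_n)\to0$.
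\end{pro}

\begin{proof}
Suppose not. By Proposition \ref{pro:loc}, every critical sequence then has a nonzero strong limit in $\cH$ after scaling and translation. By \eqref{eq:stab}, the solution $u$ with such a limit as initial datum has $E(u)\leq E_c$ and $S=\infty$ in both time directions. Every sequence $(u(t_n))$ is critical. Hence $\theta(t)\sim1$, and the normalized orbit is precompact with closure not containing zero. In particular, there is $R$ such that
\begin{equation}\label{eq:ball}
\int_{B_t}|u(t)|^2dx\gs\frac1{\lambda(t)},\qquad B_t=B(x(t),R/\lambda(t)).
\end{equation}

We next derive a Morawetz inequality. Let $a=\sqrt{\eps^2+|x|^2}$ and $A=\frac12(\nabla a\cdot D+D\cdot\nabla a)$. Hardy's inequality and interpolation give $|\lb Af,f\rb_{L^2}|\ls\|f\|^2$ uniformly in $\eps$. We have $i[-\Delta,A]=2D\cdot(\nabla^2a)D-\frac12\Delta^2a\geq0$. By the resolvent formula for the square root, used as in \cite{BHL16},
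\[
i[|D|,A]=\frac1\pi\int_0^\infty(s-\Delta)^{-1}\,i[-\Delta,A]\,(s-\Delta)^{-1}\sqrt s\,ds\geq0 .
\]
We differentiate $\lb Au,u\rb_{L^2}$ for $H^1$-solutions, approximate $u$ on compact intervals, and let $\eps\to0$. Fatou's lemma gives
\begin{equation}\label{eq:mor}
\int\iint\Big(\frac x{|x|}-\frac{x'}{|x'|}\Big)\cdot\frac{x-x'}{|x-x'|^4}\,|u(x)|^2|u(x')|^2\,dx\,dx'dt\ls1 .
\end{equation}
Note that
\[
\Big(\frac x{|x|}-\frac{x'}{|x'|}\Big)\cdot(x-x')\geq\frac{\operatorname{dist}(x',\R x)^2}{2|x'|}.
\]
By H\"older's and Sobolev's inequalities, the part of $B_t$ within distance $c/\lambda(t)$ of any line carries less than half of the mass in \eqref{eq:ball}, if $c$ is small. Therefore \eqref{eq:mor} implies
\begin{equation}\label{eq:mor2}
\int\frac{dt}{|x(t)|+1/\lambda(t)}<\infty
\end{equation}
for every choice of the origin.

Divide the forward lifespan $[0,T^+)$ into consecutive intervals $I_j$ with $S=1$. By Corollary \ref{cor:unif}, on $I_j$ we have $1/\lambda(t)\sim|I_j|\sim|I_{j+1}|$, and $x(t)$ varies by $O(|I_j|)$. If $T^+=\infty$, then $|x(t)|+1/\lambda(t)\ls1+t$. If $T^+<\infty$, then $x(t)$ has a limit, which we take as the origin, and $|x(t)|+1/\lambda(t)\ls T^+-t$. Both bounds contradict \eqref{eq:mor2}.
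\end{proof}

\subsection{Reduction to a Schr\"odinger system}
Given finitely many masses $\zeta_k>0$ and families $f=(f_k)$, $g=(g_k)$ in $L^2(\R^d)$, we write
\begin{gather*}
\lb f,g\rb=\sum_k\zeta_k\int f_k\overline{g_k}\,dx,\qquad\|f\|^2=\lb f,f\rb,\\
\|f\|_Y^2=\sum_k\|f_k\|_Y^2,\qquad V[f,g]=\sum_kV[f_k,g_k].
\end{gather*}
The \emph{velocity} $v$ is the operator which acts as $D_y/\zeta_k$ on the $k$-th component. We consider the system
\begin{equation}\label{eq:sys}
i\partial_t\psi_k=-\frac1{2\zeta_k}\Delta_y\psi_k+V[\psi]\psi_k .
\end{equation}
It conserves each $\|\psi_k\|_{L^2}$. By \eqref{eq:holder} and \eqref{eq:KT}, the existence and stability statements of Proposition \ref{pro:lwp} hold for \eqref{eq:sys}, with $Y$ in place of $Z$. The constants do not depend on the masses or on their number.

\begin{pro}\label{pro:red}
There are numbers $N_j>0$, vectors $v_j\in\R^{d-1}$, solutions $\psi_n$ of systems \eqref{eq:sys}, and consecutive intervals $I_j=I_{n,j}$, $j\geq0$, starting at $t=0$, with the following properties. They hold for each $j$ and large $n$, with constants independent of $j$.
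\begin{enumerate}
\item[(P1)] $N_j\leq N_0=1$, $v_0=0$ and $|v_{j+1}-v_j|\ls N_j$.
\item[(P2)] $\|\psi\|\sim1$, $\|\psi\|_{L^2(I_j;Y)}\ls1$ and $|I_j|\gs N_j^{-2}$.
\item[(P3)] For every $\eps>0$ there is $R$ such that, for $t\in I_j$ and a suitable $y(t)$,
\[
\|1_{|v-v_j|\geq RN_j}\psi\|+\|1_{N_j|y-y(t)|\geq R}\,\psi\|+\|1_{\zeta_k\notin[1/R,R]}\psi\|\leq\eps .
\]
\end{enumerate}
\end{pro}

\begin{proof}
Take a sequence from Proposition \ref{pro:iso}, and define $t_{n,j}$ by $S(u_n,[0,t_{n,j}])=j$. By Corollary \ref{cor:unif}, we have $\max_{j\leq2J_n}\theta(t_{n,j})\to0$ if $J_n\to\infty$ slowly enough. Move the time origin to an index where this maximum is attained, and replace $u(t)$ by $\overline u(-t)$ if necessary. After scaling and rotation we obtain a critical sequence with $\lambda(\phi_n)=1$, with $e=e(\phi_n)$ the unit vector of the $z$-axis, and with
\[
\theta(t_{n,j})\leq\theta:=\theta(\phi_n)\to0\qquad\text{for }0\leq j\leq J_n .
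\]
We may assume $J_n\leq\log(1/\theta)$. Let $N_j=\lim\theta(t_{n,j})/\theta$, and let $v_j$ be the limit of the $y$-part of $e(t_{n,j})/\theta$. Then (P1) follows from Corollary \ref{cor:unif}. Put $I_j=\theta^2[t_{n,j},t_{n,j+1}]$.

Set $R=\theta^{-1/100}$, $\nu=R^{10}\theta$ and $h=\theta^{1/2}$. On $[0,t_{n,J_n}]$ consider the norm $\|w\|_*=\|w(0)\|+\|(i\partial_t-|D|)w\|_{L^1\cH}$. We have $\|u\|_*\ls J_n$, and $\sum\|P_iu\|_*^2\leq\|u\|_*^2$ for disjoint Fourier projections $P_i$. By pigeonholing, we can divide the $\zeta$-axis into intervals $\Delta_k$ of length $h$ in such a way that the part of $u$ within $3\nu$ of their endpoints has norm $O(J_n(\nu/h)^{1/2})=o(1)$. Let $u^k$ be the part of $u$ with $\xi\in\Sigma_R$ and $\zeta\in\Delta_k$, with these strips removed. Choose $\zeta_k\in\Delta_k$ and put $u^\flat=\sum u^k$.

Now fix $J$ and work on the window $[0,t_{n,J}]$. Lemma \ref{lem:dich}(1), including \eqref{eq:tight}, gives $\|u-u^\flat\|_*\to0$. Let $V^\flat=\chi(D/\nu)V[u^\flat]$. By \eqref{eq:band}, $\|V[u^\flat]-V^\flat\|_{L^1L^\infty}\ls R^{-4}$. Interpolating between $L^2$ and $\dot H^1$ we find
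\[
(i\partial_t-|D|)u^\flat=V^\flat u^\flat+o(1)\quad\text{in }L^1\cH .
\]
Because of the removed strips, $V^\flat u^k$ has $\zeta$-support in $\Delta_k$, and $V^\flat=\chi(D/\nu)\sum V[u^k]$. By \eqref{eq:band} again, $V^\flat=\sum V[u^k]+o(1)$ in $L^1L^\infty$. On the Fourier support of $u^k$ we have, uniformly in $k$,
\[
|\xi|=(1+o(1))\zeta_k,\qquad|\xi|-\zeta=\frac{|\eta|^2}{2\zeta_k}+o(\theta^2),\qquad\frac{\eta}{\zeta_k}=\frac\eta{|\xi|}+o(\theta).
\]
Since $\theta^2t_{n,J}$ is bounded, the family
\[
\Psi_k(t,x)=\theta^{-d/2}u^k(\theta^{-2}t,\theta^{-1}x+\theta^{-2}te)
\]
solves \eqref{eq:sys} with an error whose norm is $o(1)$ in $L^1_t$.

Let $\psi$ be the exact solution with data $\Psi(0)$. By stability, $\sup_t\|\psi-\Psi\|+\|\psi-\Psi\|_{L^2Y}\to0$. In particular $\int_{I_j}\|V[\psi]\|_{L^\infty}dt\to1$, so \eqref{eq:KT} gives the bound in $L^2(I_j;Y)$. The masses $\|\psi_k\|_{L^2}$ are conserved. Hence the bound for the last term in (P3) propagates from $t=0$, and $\lambda(t)\sim1$ uniformly in $j$. The remaining claims follow from Corollary \ref{cor:unif}, since the $u^k$ are orthogonal in $L^2_z$ for each $y$.
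\end{proof}

\subsection{A long-time Strichartz estimate}
From now on $\psi=\psi_n$ is given by Proposition \ref{pro:red}, and $V=V[\psi]$. For scalar functions and for families, respectively, let
\[
b(f,g)=\iint\frac{|f(x)|^2|g(x')|^2}{|y-y'|^2}\,dx\,dx',\qquad B(f,g)=\sum_{k,l}\zeta_l\,b(f_k,g_l).
\]
By \eqref{eq:holder} and the symmetry of $b$,
\begin{equation}\label{eq:B}
B(f,g)\ls\|f\|_Y^2\|g\|^2,\qquad\sum_{\zeta_l\leq\sigma\zeta_k}\zeta_l\,b(f_k,g_l)\leq\sigma B(g,f).
\end{equation}
Since $|y|^{-2}$ is an $A_2$ weight on $\R^{d-1}$, Mikhlin multipliers in $y$ are bounded on $L^2(|y-y_0|^{-2}dy)$, see \cite{KW79}. They are thus bounded in either argument of $b$, and also on $Y$. The bounds are uniform under translation and dilation of the symbol. We use this without further comment.

The letters $L,M,N$ denote dyadic numbers. For $t\in I_j$ put $\psi_{\leq N}=\chi((v-v_j)/N)\psi$ and $\psi_{>N}=\psi-\psi_{\leq N}$. For $0<\delta\leq1$ define
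\[
[g]_\delta^2=\|g\|_Y^2+\delta^{-1}B(\psi,g),\qquad q_N=[\psi_{>N}]_1,\qquad\tilde q_N=\sum_{M\leq N}\Big(\frac MN\Big)^{\frac{11}{10}}q_M .
\]

\begin{lem}\label{lem:tri}
Let $t\in I_j$, and let $g$ have velocities in $|v-v_j|\geq4N$. Then
\[
|\lb V\psi,g\rb|\ls\delta^{1/40}\,\tilde q_N\,[g]_\delta .
\]
\end{lem}

\begin{proof}
By Cauchy--Schwarz, $|\lb V\psi_{>N},g\rb|\leq\delta^{1/2}q_N[g]_\delta$. It remains to estimate
\[
\sum_{k,l}\zeta_l\int V[\psi_k]\,\psi_{l,\leq N}\,\overline{g_l}\,dx .
\]
The product $\psi_{l,\leq N}\overline{g_l}$ has $y$-frequencies at least $2\zeta_lN$. So we may replace the kernel $|x|^{-2}$ by
\[
(1-\chi(D_y/(\zeta_lN)))|x|^{-2}=O\big(|y|^{-2}\min\{1,(\zeta_lN|y|)^{-1/2}\}\big).
\]
Let $b_l\leq b$ be the form with the majorant on the right as its kernel.

Group the pairs $(k,l)$ according to the largest dyadic $\sigma\leq\min\{1,\zeta_l/\zeta_k\}$, and let $M=\sigma N/2$. The function $|\psi_{k,\leq M}|^2$ has $y$-frequencies at most $2\zeta_lN$ and does not contribute. Hence the pairs with a given $\sigma$ contribute at most a multiple of
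\begin{equation}\label{eq:two}
\Big(\sum\zeta_l\,b_l(\psi_{k,>M},\psi_{l,\leq N})\Big)^{\frac12}\Big(\sum\zeta_l\,b(\psi_k,g_l)\Big)^{\frac12}.
\end{equation}
By \eqref{eq:B}, the second factor is $O(\min\{\delta,\sigma\}^{1/2}[g]_\delta)$. If $\sigma=1$, the first factor is $O(q_{N/2})$.

Let $\sigma<1$, so that $\zeta_l\leq2\sigma\zeta_k$. If a scalar function $f$ has $y$-frequencies in a ball of radius $2\nu$, then
\begin{equation}\label{eq:const}
|f|^2\ls\nu^{d-1}(1+\nu|y|)^{-10d}\ast_y|f|^2 .
\end{equation}
The convolution of this weight with $|y|^{-5/2}$ is $O(\nu^{1/2}|y|^{-2})$. Therefore $b_l(\,\cdot\,,\psi_{l,\leq M'})\ls(M'/N)^{1/2}b(\,\cdot\,,\psi_l)$. We split $\psi_{l,\leq N}$ at a dyadic $M'\leq N/2$ with $M'\sim\sigma^{1/2}N$. By \eqref{eq:B}, the square of the first factor in \eqref{eq:two} is
\[
\ls\sigma^{5/4}B(\psi,\psi_{>M})+\sigma B(\psi_{>M'},\psi)\ls\sigma^{5/4}q_M^2+\sigma q_{M'}^2 .
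\]
We use $\min\{\delta,\sigma\}^{1/2}\leq\delta^{1/40}\sigma^{19/40}$ and sum over $\sigma$.
\end{proof}

A \emph{block} $I$ is a union of consecutive intervals $I_j$, with a finite index set independent of $n$. We set
\begin{gather*}
K(I)=\sum_{I_j\subset I}N_j,\qquad c_N(j)=\lim_n\sup_{t\in I_j}\|\psi_{>N}\|,\\
Q_N(I)=\lim_n\|q_N\|_{L^2(I)},\qquad\tilde Q_N=\sum_{M\leq N}\Big(\frac MN\Big)^{\frac{11}{10}}Q_M .
\end{gather*}
The quantity $Q_N^2$ is additive over blocks, and $Q_N(I_j)\ls1$. Moreover,
\begin{equation}\label{eq:single}
c_N(j)+Q_N(I_j)\to0\quad\text{as }N/N_j\to\infty,\text{ uniformly in }j .
\end{equation}
For $c_N$, and hence for the term $B(\psi,\psi_{>N})$, this is (P3). Dividing $I_j$ into $k$ intervals on which $\int\|V\psi\|dt\ls1/k$, we also get $\lim\|\psi_{>N}\|_{L^2Y}^2\ls k(c_N+1/k)^2$ from \eqref{eq:KT}.

The next lemma is the main step. It uses that a fast wave passes the slow part of the solution only once, however long the block is. For the use of interaction identities to prove bilinear estimates we refer to \cite{PV09,IT23}.

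\begin{lem}\label{lem:step}
Let $\delta$ be a small dyadic number. If a block satisfies $K(I)\leq\delta^2N$ and $\tilde Q_{\delta N}(I)\leq\delta^{1/2}$, then
\begin{equation}\label{eq:step}
Q_N(I)+\max_{I_j\subset I}c_N(j)\leq C\min_{I_j\subset I}c_{\delta N}(j)+C\delta^{1/40}\tilde Q_N(I),
\end{equation}
where $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
By (P1) and a Galilean transformation, we may assume $|v_j|\leq\delta N/100$ on $I$. Write $\chi_0=\chi(v/(\delta N))$, $f=\chi_0\psi$, and
\[
W(t,y)=\sum_k\int\frac{|\psi_k(t,x')|^2}{|y-y'|^2}\,dx' .
\]

{\it Step 1.} Let $\zeta>0$, and let $\varphi$ be a scalar solution of $(i\partial_t+\frac1{2\zeta}\Delta_y)\varphi=F$ with Fourier support in $\eta_1\geq c\zeta N$, where $c=c(d)>0$. We claim that on $I$, for large $n$,
\begin{equation}\label{eq:kato}
\iint W|\varphi|^2\ls\delta\Big(\|\varphi\|_{L^\infty L^2}^2+\zeta^{-1}\|\varphi\|_{L^2Y}^2+\iint|F||\varphi|\Big).
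\end{equation}
By truncation we may assume that $\varphi$ has bounded $y$-frequencies. The contribution of $\psi-f$ to $W$ is $O(q_{\delta N/4}^2)$ in $L^\infty$, which has time integral $O(\delta)$. The components $f_k$ with $\delta\zeta_k>c\zeta$ have total $L^2$-mass $O(\delta/\zeta)$, so \eqref{eq:holder} takes care of them.

For the other $k$ let $\nu_k=\delta\zeta_kN$. Choose an even function $\omega(s)\sim(1+s^2)^{-1/2}$ with Fourier support in $[-\frac1{100},\frac1{100}]$, and let $\Omega(s)=\int_0^s\omega^2$. The functional
\[
G(t)=\sum_k\zeta_k\iint\Omega(\nu_k(y_1-y_1'))\,|\varphi(x)|^2|f_k(x')|^2\,dx\,dx'
\]
satisfies $|G|\ls\|\varphi\|_{L^2}^2$. We differentiate it using the continuity equations.

For a real weight $w$ we have $\int w^2\re(\overline\varphi D_{y_1}\varphi)=\lb D_{y_1}(w\varphi),w\varphi\rb_{L^2}$. Take $w=\omega(\nu_k(y_1-y_1'))$. Then $w\varphi$ has first velocity component at least $cN/2$, while $wf_k$ has speed at most $3\delta N$. So the currents contribute to $G'$ at least a positive multiple of
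\[
N\sum_k\zeta_k\nu_k\iint\omega^2(\nu_k(y_1-y_1'))|\varphi(x)|^2|f_k(x')|^2\gs\frac1\delta\sum_kb(f_k,\varphi).
\]
In the last step we used \eqref{eq:const} for $f_k$: the convolution of that weight with $|y|^{-2}$ is $O(\nu_k^2\omega^2(\nu_ky_1))$.

The source $F$ contributes $O(\int|F||\varphi|dx)$. The source in the equation for $f$ contributes $2\im\lb\chi_0(V\psi),\beta f\rb$, where
\[
\beta_k(y')=\int\Omega(\nu_k(y_1-y_1'))|\varphi(x)|^2dx,
\]
and $\beta_k=0$ for the excluded $k$. As $V$ and $\beta$ are real, this equals $2\im\lb V\psi,g\rb$ with $g=(\chi_0\beta\chi_0-\beta)\psi$. The function $\beta_k$ has frequencies at most $\nu_k/50$. Hence $g$ has velocities in $|v|\geq\frac9{10}\delta N$, and it does not change if $\psi$ is replaced by $\psi_{>\delta N/4}$. Lemma \ref{lem:tri}, with parameter $1$ and at level $\delta N/8$, bounds this term by $C\tilde q_{\delta N}^2\|\varphi\|_{L^2}^2$. Integrating $G'$ over $I$ proves \eqref{eq:kato}.

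{\it Step 2.} Choose Mikhlin symbols $m_\alpha$, $1\leq\alpha\leq2(d-1)$, with sum one on $|v|\geq1/2$. We arrange that a further Mikhlin symbol $\tilde m_\alpha$ equals one on the support of $m_\alpha$ and is supported in one of the half-spaces $\pm v^i\geq c$. Let $P=m_\alpha(v/N)$ and $\tilde P=\tilde m_\alpha(v/N)$, where $v=D_y/\zeta$. Put
\[
\|\varphi\|_\cY^2=\|\varphi\|_{L^2Y}^2+\frac\zeta\delta\iint W|\varphi|^2 .
\]
This is a lattice norm in which $P$ and $\tilde P$ are bounded. We claim that a solution $\varphi=\tilde P\varphi$ with source $F$ satisfies
\begin{equation}\label{eq:robust}
\|\varphi\|_\cY+\zeta^{\frac12}\|\varphi\|_{L^\infty L^2}\ls\zeta^{\frac12}\|\varphi(t_0)\|_{L^2}+\zeta\|F\|_{\cY^*},\qquad t_0\in I .
\end{equation}
Indeed, \eqref{eq:KT} and \eqref{eq:kato} show that the free evolution composed with $\tilde P$ maps $L^2$ to $\cY$ with norm $O(\zeta^{1/2})$. They also show that the retarded and advanced operators composed with $\tilde P$ map $L^2Y^*$ to $\cY$ with norm $O(\zeta)$. By duality, $\|\varphi\|_{L^2Y}$ and $\zeta^{1/2}\|\varphi\|_{L^\infty L^2}$ are bounded by the right hand side of \eqref{eq:robust}. We insert this in \eqref{eq:kato} and use $\iint|F||\varphi|\leq\|F\|_{\cY^*}\|\varphi\|_\cY$. Since $W\in L^1L^\infty$, the norm $\|\varphi\|_\cY$ is finite and can be absorbed.

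{\it Step 3.} Apply \eqref{eq:robust} to each component of $P\psi$, square and sum. The source terms add up to the square of
\[
\sup\Big\{\Big|\int_I\lb V\psi,Pg\rb\,dt\Big|:\ \int_I[g]_\delta^2\,dt\leq1\Big\}.
\]
By Lemma \ref{lem:tri}, this supremum is $O(\delta^{1/40}\|\tilde q_N\|_{L^2(I)})$. Finally, $\|P\psi\|\ls\|\psi_{>\delta N}\|$, and $\psi_{>N}$ arises from $\sum_\alpha m_\alpha(v/N)\psi$ by a Mikhlin multiplier. This gives \eqref{eq:step}.
\end{proof}

We now fix $\delta$ so small that $C\delta^{1/40}$ is less than a sufficiently small absolute constant.

\begin{pro}\label{pro:long}
There is a small $\mu>0$ such that \eqref{eq:step} holds whenever $K(I)\leq\mu N$. For all blocks and all $N$,
\begin{equation}\label{eq:long}
Q_N(I)^2\ls1+K(I)/N .
\end{equation}
Moreover,
\begin{equation}\label{eq:littleo}
\lim_{N\to\infty}\ \sup_{K(I)\leq\mu N}\ \sum_{M\leq N}\frac MN\,Q_M(I)=0 .
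\end{equation}
\end{pro}

\begin{proof}
Let $\eps\ll\delta$, and let $\mu\leq\eps^4$ be small. We show by induction on $N$ that $K(I)\leq\mu N$ implies $Q_N(I)\leq\eps$. Among the subblocks of any fixed block the statement is empty for small $N$, which starts the induction.

Let $K(I)\leq\mu N$ and $M=\sigma N<N$. There are at most $1/\sigma$ indices with $N_j>\mu M$. The rest of $I$ splits into $O(1/\sigma)$ blocks with $K\leq\mu M$, to which the induction hypothesis applies. An exceptional interval with $N_j\leq\sqrt\mu M$ has $Q_M(I_j)\leq\eps$ by \eqref{eq:single}. There are at most $\sqrt\mu/\sigma$ other exceptional intervals. Hence $Q_M(I)^2\ls\eps^2/\sigma$.

It follows that $\tilde Q_{\delta N}\ls\eps\delta^{-1/2}$, so Lemma \ref{lem:step} applies. Also $\tilde Q_N\leq Q_N+O(\eps)$. By \eqref{eq:single}, $c_{\delta N}(j)\ll\eps$ if $\mu$ is small. Now \eqref{eq:step} gives $Q_N\leq\eps$. This closes the induction, and \eqref{eq:long} follows by subdivision.

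Let $\gamma=\limsup_{N\to\infty}\sup_{K(I)\leq\mu N}Q_N(I)$. As $N_j\leq1$, there are no exceptional indices when $\sigma$ is fixed and $N$ is large. So the corresponding upper limit of $Q_{\sigma N}(I)$ is $O(\gamma\sigma^{-1/2})$. By dominated convergence, \eqref{eq:step} and \eqref{eq:single} give $\gamma\leq\gamma/2$. Hence $\gamma=0$, and dominated convergence yields \eqref{eq:littleo}.
\end{proof}

\subsection{Exclusion of the concentrating packets}
As in \cite{D12}, we distinguish whether $\sum N_j$ converges. The two propositions below contradict each other.

\begin{pro}\label{pro:casc}
We have $\sum_jN_j=\infty$.
\end{pro}

\begin{proof}
Suppose not, and let $K=\sum_{j\geq J}N_j$, where $J$ will be large. Let $Q_N$ be the supremum of $Q_N(I)$ over all blocks starting with $I_J$. Since $N_j\to0$, estimates \eqref{eq:step} and \eqref{eq:single} give
\[
Q_N+c_N(J)\leq C\delta^{1/40}\tilde Q_N\qquad\text{for }N\geq K/\mu .
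\]
For $N<K/\mu$ we have $Q_N+c_N(J)\ls(K/N)^{21/20}$ by \eqref{eq:long}. As $\frac{21}{20}<\frac{11}{10}$, this bound extends to all $N$ by induction. At the left endpoint $t_J$ of $I_J$ we obtain
\[
\lim_n\|(v-v_J)\psi_{\leq L}(t_J)\|\ls\sum_NN\min\{1,(K/N)^{21/20}\}\ls K,
\]
uniformly in $L$.

Let $\psi'$ solve \eqref{eq:sys} with $\psi'(t_J)=\psi_{\leq L}(t_J)$. If $L$ is large in terms of $J$, then by stability $\psi'$ exists on $[0,t_J]$, and $\|\psi'(0)-\psi(0)\|$ is as small as we wish. Stability applied to translates in $y$ shows that $\nabla_y\psi'$ stays in $L^2$. The conservation of energy, momentum and mass for \eqref{eq:sys} shows that
\[
\|(v-v_J)\psi'\|^2+\sum_k\int V[\psi']|\psi_k'|^2dx
\]
is constant. By Hardy's inequality in $y$, the second term is at most
\[
2\sum_{\zeta_k\leq\zeta_l}b(\psi_k',\psi_l')\ls\sum_{\zeta_k\leq\zeta_l}\zeta_k^2\|(v-v_J)\psi_k'\|_{L^2}^2\|\psi_l'\|_{L^2}^2\ls\|(v-v_J)\psi'\|^2 .
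\]
Hence $\|(v-v_J)\psi'(0)\|\ls K$. Using Hardy's inequality once more,
\[
\sum_{\zeta_k\leq R}\zeta_k\int_{|y-y(0)|\leq R}|\psi_k'(0)|^2dx\ls R^4K^2 .
\]
By (P2) and (P3), the left hand side is $\gs1$ for some $R$ independent of $J$. This is impossible for large $J$.
\end{proof}

\begin{pro}\label{pro:imor}
We have $\sum_jN_j<\infty$.
\end{pro}

\begin{proof}
Suppose not. We use an interaction Morawetz functional \cite{CKSTT04}, truncated to bounded velocities as in \cite{D12}.

{\it Step 1: Light components.} Write $\psi=\psi^\ell+\psi^\sharp$, where $\psi^\ell$ consists of the components with $\zeta_k\leq\zeta_*$. Given a small $\eps>0$, by (P3) we can fix $\zeta_*>0$ such that $\sum_k\min\{\zeta_k,\zeta_*\}\|\psi_k\|_{L^2}^2\leq\eps^2$. For the components of $\psi^\ell$ we apply \eqref{eq:KT} with $F_1=V[\psi^\ell]\psi_k$ and $F_2=V[\psi^\sharp]\psi_k$. By \eqref{eq:holder}, $\zeta_k\|F_2\|_{Y^*}\ls\eps^2\|\psi_k\|_Y$. Hence
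\[
\|\psi^\ell\|_{L^2Y}\ls\eps+\eps\|\psi^\ell\|_{L^2Y}^2+\eps^2\|\psi^\ell\|_{L^2Y}.
\]
By continuity, on every block
\begin{equation}\label{eq:light}
\|V[\psi^\ell]\|_{L^1L^\infty}\ls\eps^2 .
\end{equation}

{\it Step 2: The functional.} Take a block $I$ starting with $I_0$ for which $K=K(I)$ is very large. Choose $L$ with $\mu L/2<K\leq\mu L$. Then $|v_j|\leq L/100$ on $I$, and we may assume $\zeta_*L\geq100$. In the rest of the proof, $o(\cdot)$ refers to $L\to\infty$, after taking the limit in $n$.

Let $\chi_L=\chi(v/L)$ and $f=\chi_L\psi^\sharp$. Define functions of $(t,y)$ by
\[
\rho_\alpha=\sum_k\zeta_k^\alpha\int|f_k|^2dz\quad(\alpha=0,\pm1),\qquad\pi=\sum_k\int\im(\overline{f_k}\nabla_yf_k)\,dz .
\]
Let $a=\varphi\ast|y|$, where $\varphi\geq0$ is a radial Schwartz function on $\R^{d-1}$ with $\varphi(0)>0$ and with Fourier support in the unit ball. Then $a$ is convex, and $\nabla a$ and $\nabla^2a$ are bounded. Up to a positive factor, $-\Delta^2a$ equals $\varphi$ if $d=4$, and $\varphi\ast|y|^{-3}$ if $d\geq5$. Set
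\[
\cM(t)=\iint\nabla a(y-y')\cdot\pi(y)\,\rho_1(y')\,dy\,dy' .
\]
As $\nabla a$ is odd, we may replace $\pi$ by $\pi-v_j\rho_1$. By (P3),
\begin{equation}\label{eq:bdry}
|\cM|\ls\|(v-v_j)f\|=o(L).
\end{equation}

{\it Step 3: The linear terms.} Let $T=\sum_k\zeta_k^{-1}\int\re(\nabla_yf_k\otimes\nabla_y\overline{f_k})\,dz$. The linear part of \eqref{eq:sys} contributes to $\cM'$ the expression
\begin{align*}
&\iint\nabla^2a(y-y'):\big(T(y)\rho_1(y')-\pi(y)\otimes\pi(y')\big)\,dy\,dy'\\
&\qquad-\frac14\iint\Delta^2a(y-y')\,\rho_{-1}(y)\rho_1(y')\,dy\,dy' .
\end{align*}
By Cauchy--Schwarz, $\pi\otimes\pi\leq\rho_1T$ and $\rho_0^2\leq\rho_{-1}\rho_1$. After symmetrization in $y,y'$, the first integral is nonnegative, and the second term is at least $-\frac14\iint\Delta^2a(y-y')\rho_0(y)\rho_0(y')$.

By (P2) and (P3), at each $t\in I_j$ the density $\rho_0$ has mass $\gs1$ in a ball of radius $O(1/N_j)$. Since $N_j\leq1$, the last expression is therefore $\gs N_j^3$. For $d=4$ this follows by covering the ball with $O(N_j^{-3})$ small cubes and using Cauchy--Schwarz. As $|I_j|\gs N_j^{-2}$, the integral of the linear terms over $I$ is at least $c_0K$, where $c_0>0$ does not depend on $\eps$ or $L$.

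{\it Step 4: The nonlinear terms.} Let $A=\nabla a\ast\rho_1$, and define the symmetric operator
\[
\cA=\tfrac12(A\cdot v+v\cdot A)-\sum_i\partial_ia\ast\pi_i=A\cdot(v-v_j)+\gamma .
\]
Here $\gamma$ acts by multiplication on each component. We have $|A|+|\dv A|\ls1$ and $|\gamma|\ls L$. Both $A$ and $\gamma$ have frequencies at most $1$, so $\cA$ changes the velocities of $\psi^\sharp$ by at most $L/100$. The nonlinearity contributes $2\im\lb V\psi,\chi_L\cA\chi_L\psi^\sharp\rb$ to $\cM'$.

Split $\psi^\sharp=s+h$ with $s=\chi(8v/L)\psi^\sharp$, and let $\mathsf q=\sum_{M\leq L}(M/L)q_M$. By \eqref{eq:littleo}, $\int_I\mathsf q^2dt=o(1)$. A dyadic decomposition in $|v-v_j|$ gives
\begin{equation}\label{eq:hs}
[h]_1\ls\mathsf q,\qquad[(v-v_j)s]_1\ls L\mathsf q .
\end{equation}
Since $\chi_L\cA\chi_Ls=\cA s$, we have to consider the three terms
\[
\lb V\psi,\chi_L\cA\chi_Lh\rb,\qquad\lb Vh,\cA s\rb,\qquad\lb Vs,\cA s\rb .
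\]
The first is $O(L\mathsf q^2)$ by Lemma \ref{lem:tri}. In the second, the part $A\cdot(v-v_j)s$ gives $O(L\mathsf q^2)$ by Cauchy--Schwarz and \eqref{eq:hs}. The other part is the conjugate of $\lb V\psi,\overline\gamma h\rb-\lb Vh,\overline\gamma h\rb$, which is $O(L\mathsf q^2)$ by Lemma \ref{lem:tri} and \eqref{eq:hs}.

With $\varrho=\sum_l|s_l|^2$, the third term gives
\[
2\im\lb Vs,\cA s\rb=\int V\dv_y(A\varrho)\,dx .
\]
We write $V=V[s]+V[\psi^\ell]+V'$, where $V'=\re V[h,\psi^\sharp+s]$. The part $V[s]$ contributes the limit as $\tau\to0$ of
\[
\iint\frac{(A(y)-A(y'))\cdot(y-y')}{(\tau^2+|x-x'|^2)^2}\,\varrho(x)\varrho(x')\,dx\,dx' .
\]
This is nonnegative because $A$ is a monotone vector field. Since $\|\dv_y(A\varrho)\|_{L^1}\ls L$, the part $V[\psi^\ell]$ contributes $O(\eps^2L)$ after integration in time, by \eqref{eq:light}.

It remains to treat $V'$. Note that $|\nabla_y|s_l|^2|\leq2\zeta_l|s_l||(v-v_j)s_l|$. Cauchy--Schwarz, \eqref{eq:B} and \eqref{eq:hs} give
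\begin{equation}\label{eq:last}
\Big|\int V'A\cdot\nabla_y\varrho\,dx\Big|\ls B(h,s)^{\frac12}B(\psi,(v-v_j)s)^{\frac12}\ls L\mathsf q^2 .
\end{equation}
For the term $\int V'(\dv A)\varrho\,dx$, let $s_l'=\chi(\zeta_l(v-v_j))s_l$. The function $s_l-s_l'$ arises from $\zeta_l(v-v_j)s_l$ by Mikhlin multipliers. So replacing $\varrho$ by $\varrho'=\sum|s_l'|^2$ causes an error which is bounded as in \eqref{eq:last}.

The function $(\dv A)\varrho'$ has $y$-frequencies at most $5$, and its $L^1$-norm is $O(1/\zeta_*)=O(L)$. Since $h$ has velocities $|v|\geq L/8$ and $\zeta_*L\geq100$, only velocities $|v|\geq L/16$ of the factor $\psi^\sharp+s$ contribute. We may thus replace $V'$ by $\re V[h,(1-\chi(32v/L))(\psi^\sharp+s)]$, which is $O(\mathsf q^2)$ in $L^\infty$. This term is again $O(L\mathsf q^2)$.

{\it Step 5.} Integrating $\cM'$ over $I$ and using \eqref{eq:bdry}, we arrive at
\[
\tfrac12c_0\mu L\leq c_0K\leq C\eps^2L+o(L).
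\]
This is false if $\eps$ is small and $L$ is then taken large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}\label{sub:end}
Propositions \ref{pro:casc} and \ref{pro:imor} show that the assumption $E_c<\infty$ was false. So $\mathcal S(E)<\infty$ for all $E$, and Part (1) follows from Proposition \ref{pro:lwp}.

For Part (2), write $\sqrt{-\Delta+m^2}=|D|+G_m$. The operator $G_m$ has norm at most $m$ on every Sobolev space. Treating $G_mu$ as a source term, the proof of Proposition \ref{pro:lwp} gives a local solution in $H^{1/2}$. It conserves $E_m$ and the $L^2$-norm, and it extends as long as $S$ is finite.

With $E=E_m(\phi)$ we have $E_0(u(t))\leq E$ at all times. On an interval $J$, the source $G_mu$ has norm at most $m|J|E^{1/2}$ in $L^1\cH$. If $m|J|$ is small in terms of $E$, comparison with the massless solution by \eqref{eq:stab} gives $S(u,J)\leq\mathcal S(E)+1$. Hence
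\[
S(u,I)\leq C(E)(1+m|I|)
\]
on every interval of existence, and $u$ is global.

Regularity in $H^s$ persists for $s\leq1$ by Lemma \ref{lem:mult}. For $s>1$ it then follows from $\|V[u]u\|_{H^s}\ls\|u\|_{H^1}^2\|u\|_{H^s}$, a consequence of the fractional Leibniz rule and the inequalities of Hardy and Hardy--Littlewood--Sobolev. On a compact time interval the flow map is locally a finite composition of analytic maps. \qed

\section{Ill-posedness}\label{sect:ill}
\noindent
Let $d=3$, $\omega(\xi)=\sqrt{|\xi|^2+m^2}$ and $U_m(t)=e^{-it\omega(D)}$. If the flow map is $C^3$ at zero, then the cubic Picard iterate is bounded, see \cite{MST01}. Theorem \ref{thm:ill} is therefore a consequence of the next statement.

\begin{pro}
For every sufficiently small $t>0$, the cubic map
\[
\mathcal N_t(\phi)=\int_0^tU_m(t-\tau)\big(V[U_m(\tau)\phi]\,U_m(\tau)\phi\big)\,d\tau
\]
does not satisfy an estimate $\|\mathcal N_t(\phi)\|_{H^{1/2}}\ls\|\phi\|_{H^{1/2}}^3$.
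\end{pro}

\begin{proof}
We stretch the cube of \cite[Proposition 3.1]{HL14} in the radial direction. For large $\lambda$ let $\widehat\phi$ be the characteristic function of
\[
[\lambda,4\lambda]\times[-3\sqrt\lambda,3\sqrt\lambda]^2 ,
\]
so that $\|\phi\|_{H^{1/2}}\sim\lambda^{3/2}$. In $\R^3$ the Fourier transform of $|x|^{-2}$ is a positive multiple of $|\sigma|^{-1}$. Hence $|\widehat{\mathcal N_t(\phi)}(\xi)|$ is a constant times
\[
\Big|\int_0^t\iint e^{i\tau r}\,\frac{\widehat\phi(\xi')\,\widehat\phi(\xi'-\sigma)\,\widehat\phi(\xi-\sigma)}{|\sigma|}\,d\xi'd\sigma\,d\tau\Big|,
\]
where $r=\omega(\xi)-\omega(\xi')+\omega(\xi'-\sigma)-\omega(\xi-\sigma)$. On the box we have $\omega(\xi)=\xi_1+O(1)$. The linear terms cancel, so $r=O(1)$ for $\xi$ in the box, and $\cos(\tau r)\geq1/2$ if $t$ is small.

Restrict $\xi$ and $\xi'$ to $[2\lambda,3\lambda]\times[-\sqrt\lambda,\sqrt\lambda]^2$, and $\sigma$ to $[-\lambda,\lambda]\times[-\sqrt\lambda,\sqrt\lambda]^2$. The integral of $|\sigma|^{-1}$ over the latter set is $\gs\lambda\log\lambda$. Thus $|\widehat{\mathcal N_t(\phi)}(\xi)|\gs t\lambda^3\log\lambda$ for these $\xi$, and
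\[
\|\mathcal N_t(\phi)\|_{H^{1/2}}\gs t\lambda^{9/2}\log\lambda\sim t\log\lambda\,\|\phi\|_{H^{1/2}}^3 .
\]
Letting $\lambda\to\infty$ finishes the proof.
\end{proof}

\end{document}
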